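\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Existence of classical free vibrations of every period for a nonlinear string}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the string $u_{tt}-u_{xx}+mu\pm|u|^{p-1}u=0$ with fixed ends, where $p$ is large and is not an odd integer. We prove that it has infinitely many classical $T$-periodic solutions for every $T>0$. No arithmetic condition is imposed on $T$ or on $m$. Resonant modes are not avoided by excluding parameters: each of them is excited to a small amplitude at which the nonlinearity detunes it.
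\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the \textbf{free vibrations}, that is, the nonstationary time-periodic solutions, of
\begin{equation}\label{string}
u_{tt}-u_{xx}+mu\pm f(u)=0,\qquad u(t,0)=u(t,\pi)=0,\qquad f(u)=|u|^{p-1}u .
\end{equation}

Rabinowitz \cite{R} proved that a superlinear string has free vibrations of every period $T\in\pi\mathbb Q$; see also \cite{BCN} and the survey \cite{B}. Whether every period occurs is a long-standing question. For irrational $T/\pi$ the eigenvalues $j^2-(2\pi n/T)^2$ of the wave operator are in general dense in $\mathbb R$, and one meets \emph{small divisors}.

The usual remedy, due for wave equations to Wayne and Craig \cite{W,CW}, is to discard the frequencies at which a divisor is too small. For the massless string, Lidskii and Shulman \cite{LS}, Bambusi and Paleari \cite{BP} and Berti and Bolle \cite{BB1} obtained null sets of frequencies. Gentile, Mastropietro and Procesi \cite{GMP} and Berti and Bolle \cite{BB2} obtained Cantor sets of positive measure. All these sets are nowhere dense, so even after rescaling they give only a meagre set of periods. Arioli and Koch \cite{AK} and Ficek and Maliborski \cite{FM} found numerically, for the cubic string, secondary branches on which a high mode is excited. It is suggested in \cite{FM} that these branches are related to the gaps of the Cantor sets and that solutions exist at all frequencies.

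Here \textbf{we prove that \eqref{string} has classical free vibrations of every period} when $p$ is large and not an odd integer. We know of no earlier result of this kind for a superlinear string.

\subsection{Main result and sketch of the proof}

\begin{theorem}\label{main}
There is $p_0$ with the following property. Let $p\ge p_0$ be a real number which is not an odd integer, let $m\in\mathbb R$, and take either sign in \eqref{string}. For every $T>0$, equation \eqref{string} has nonstationary $T$-periodic solutions of class $C^{\lfloor p/2\rfloor}$ with arbitrarily large supremum. Every sufficiently small $T$ is the minimal period of a solution of this class.
\end{theorem}

This follows by scaling from a bifurcation theorem without Cantor gaps. Put $\rho=\lfloor0.55p\rfloor$, and let $v$ be the solution of the linear wave equation given by Lemma \ref{profile} below.

\begin{theorem}\label{local}
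For $p$ as above there is $\delta_0>0$ such that, for all $0<|\delta|\le\delta_0$ and $|\mu|\le|\delta|$, the equation
\begin{equation}\label{scaled}
(1+\delta)u_{\tau\tau}-u_{xx}+\delta(\mu u+f(u))=0
\end{equation}
has a solution $u\in H^\rho((\mathbb R/2\pi\mathbb Z)^2)$, odd in $\tau$ and in $x$. It tends to $v$ in $H^\rho$ as $\delta\to0$, uniformly in $\mu$.
\end{theorem}

Once the mean of $f'(u)$ is included in the divisors, the dangerous Fourier modes form finite blocks at lacunary frequencies $N_1\ll N_2\ll\cdots$. We eliminate all other modes and solve for the blocks in turn. Each block has at most one very small eigenvalue $\lambda$. The amplitude $a$ of its eigenfunction obeys, to leading order,
\[
\varphi+\lambda a+c_*a^3=0 .
\]
If $c_*\neq0$, this has a small root however small $\lambda$ is. Two facts allow us to repeat the step indefinitely.

First, the force $\varphi$ is \emph{bounded from below}. The nodal lines $\tau=0$ and $x=0$ cross, and the singularity of $f(u)$ at the crossing gives $|\varphi|\asymp N_k^{-2p-2}$. Hence the root with $a\varphi>0$ is nondegenerate when $c_*<0$.

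Second, \emph{$c_*$ stays negative}. The modes excited earlier change $c_*$ at leading order, but they can only weaken one of its two negative terms, and they leave the other intact.

\begin{remark}
For odd integers $p$ the singularity disappears, and with it the lower bound on $\varphi$. Those exponents, and in particular the cubic string, are not covered. We have not computed $p_0$.
\end{remark}

\section{Analysis of the linearized problem}

\subsection{Setting}

Brackets denote the mean value and the normalized $L^2$ product on the torus. The norms of $L^2$ and $H^s$ are $\|\cdot\|$ and $\|\cdot\|_s$. We give $\mathbb Z^2$ the maximum norm and put
\[
\|h\|_\cA=\sum_\nu|\hat h(\nu)|,\qquad \tail_L(h)=\sum_{|\nu|>L}|\hat h(\nu)| .
\]
Then $\|h\|_\cA^2\lesssim\|h\|\,\|h\|_2$. Fourier projections are written $P_X$, $P_{>L}$, and so on.

Let $\cH$ be the real Hilbert space with orthonormal basis $2\sin n\tau\sin jx$, where $n,j>0$ are odd. A \emph{site} is a pair $\nu=(n,j)$ of odd integers. It is \emph{diagonal} if $|n|=|j|$, and $P_d$ is the projection on the diagonal sites. The functions $f$ and $f''$ map $\cH\cap L^\infty$ to itself. With $\omega=\sqrt{1+\delta}$, equation \eqref{scaled} reads
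\[
\cF(u):=Du+\mu u+f(u)=0,\qquad D(\nu)=\frac{j^2-\omega^2n^2}{\delta}.
\]
On diagonal sites $D(\nu)=-n^2$.

Implicit constants, and $c,C>0$, may depend on $p$. The symbol $o(1)$ refers to $\delta\to0$, and is uniform in $\mu$ and in all block indices. Exponents written $C_0$ are \emph{absolute} constants, which may change from line to line. We take $p_0$ large compared with all of them.

\subsection{The limiting profile}

\begin{lemma}\label{profile}
For large $p$ there is $v\in P_d\cH$, of class $C^{\lfloor p\rfloor}$, with $Dv+P_df(v)=0$ and the following properties.
\begin{itemize}
\item[(i)] $v=U_0\sin\tau\sin x$ with $\min U_0>0$.
\item[(ii)] $L_0=D+P_df'(v)P_d$ is invertible on $P_d\cH$.
\item[(iii)] $\gamma:=\av{f'''(v)}>0$ and $\kappa_0:=\gamma-\av{f''(v),L_0^{-1}P_df''(v)}<0$.
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{appA}. We put $M_0=\av{f'(v)}>0$.

\subsection{Splitting of the Fourier lattice}

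Call a site \emph{near} if $|D(\nu)|\le|\delta|^{-1/4}$. Let $Z$ be the set of nondiagonal sites with $|D(\nu)+M_0|\le M_0/4$, and let $R$ be the set of all other sites.

We group the sites of $Z$ in the positive quadrant according to their direction. A group, together with its reflections in the axes, is a \emph{block} $Z_k$. Let $e_k=(q_k,q_k')$ be its primitive vector, and put
\[
t_k=\sqrt{-M_0/D(e_k)},\qquad N_k=t_kq_k,\qquad r_k=N_k^{-(2p+2)/3}.
\]
The group consists of the $te_k$ with $t$ odd and $3/4\le(t/t_k)^2\le5/4$. In particular $t_k>0.89$. We number the blocks by increasing $N_k$, and write $\cH_k=P_{Z_k}\cH$. For Liouville $\omega$ the dimension of $\cH_k$ may be unbounded.

\begin{lemma}\label{arith}
(i) A nondiagonal near site is at distance $\gtrsim1/|\delta|$ from every other near site.

(ii) $q_1\ge1/|\delta|$ and $q_{k+1}\gtrsim N_k/|\delta|$.

(iii) If $\nu$ is in the positive quadrant and $N_k/2\le|\nu|\le3N_k$, then $|D(\nu)|\gtrsim t_k|\det(\nu,e_k)|/|\delta|$.

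(iv) If $\nu\in Z_l$, $i\le l$ and $0<|\nu'|\le q_i/10$, then $|D(\nu+\nu')|\gtrsim q_l/(|\delta|q_i)$.
\end{lemma}

\begin{proof}
We work in the positive quadrant. With $\nu_\pm=j\pm\omega n$ we have $\delta D(\nu)=\nu_+\nu_-$ and
\begin{equation}\label{det}
2\omega\det(\nu,\nu')=\nu_+\nu'_--\nu_-\nu'_+ .
\end{equation}
A nondiagonal near site satisfies $2n\le|j^2-n^2|\le|\delta|n^2+|\delta|^{3/4}$, so $n\ge1/|\delta|$. This applies also to its primitive vector. By \eqref{det}, two near sites of comparable length have determinant $O(|\delta|^{3/4})$, and are therefore parallel. This proves (i).

Next, $|(e_k)_-|\lesssim|\delta|/N_k$. So \eqref{det} gives
\begin{equation}\label{minus}
|\nu_-|\gtrsim|\det(\nu,e_k)|/q_k\qquad\text{for all }\nu\in\mathbb Z^2,\ |\nu|\le3N_k .
\end{equation}
This gives (iii). A site $\nu\in Z_k$ has $|\nu_-|\lesssim|\delta|/N_k$, and \eqref{minus} with $k+1$ in place of $k$ gives (ii). In (iv), $\nu'$ is not parallel to $e_i$. Hence $|(\nu+\nu')_-|\gtrsim1/q_i$, while $(\nu+\nu')_+\gtrsim q_l$.
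\end{proof}

We now invert the linearized operator on $R$. As in \cite{BB2,BIS}, the mean of the potential is kept in the principal part.

\begin{lemma}\label{green}
Let $V$ be real, even in $\tau$ and $x$, with even frequencies, and let $\|V-f'(v)\|_\rho=o(1)$. Then $G=(P_R(D+V)P_R)^{-1}P_R$ exists on $\cH$. Put $J=(1+|D|)^{-1}$.
\begin{itemize}
\item[(i)] $\|Gh\|_s\lesssim\|Jh\|_s$ for $0\le s\le\rho$, and $Gf''(v)=L_0^{-1}P_df''(v)+o(1)$ in $L^2$.
\item[(ii)] If $X,Y$ are symmetric sets of sites at distance $L\ge|\delta|^{-1/2}$ or more, then
\[
\|P_XGP_Y\|\lesssim L^{-10p}+\tail_{L/20p}(V).
\]
\end{itemize}
The same holds if $M_0/4$ is replaced by $M_0/100$ in the definition of $Z$.
\end{lemma}

\begin{proof}
Let $L^0$ be $L_0$ on the diagonal sites and $D+M_0$ on the other sites of $R$. Then $J^{1/2}L^0J^{1/2}$ has a bounded inverse. The operator $P_R(D+V)P_R-L^0$ is bounded, and by Lemma \ref{arith}(i) its compression to the near sites is $o(1)$. On the other sites $J=o(1)$. A Neumann series shows that $G$ exists and equals $(L^0)^{-1}P_R+o(1)$. Since $|D(\nu)|\to\infty$ at each fixed nondiagonal site, the formula for $Gf''(v)$ follows.

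Commuting with derivatives gives $\|Gh\|_\rho\lesssim\|h\|_\rho+\|Gh\|_{\rho-1}$. By interpolation, $G$ is bounded on $H^s$. The identity $G=(1+G(i-V))(D+i)^{-1}P_R$ completes (i).

For (ii) we use the argument of Combes and Thomas \cite{CT}. Truncating $V$ at frequency $L/20p$ changes $G$ by $O(\tail_{L/20p}V)$. Conjugate the truncated operator by $\exp(\alpha\min(L,\operatorname{dist}(\nu,Y)))$, where $\alpha=10p\log L/L$. This changes it by at most $\sum|\hat V(\nu)|\alpha|\nu|L^{1/2}=o(1)$, so its inverse stays bounded.
\end{proof}

\subsection{Reduction to the blocks}

Call $w\in P_Z\cH$ \emph{admissible} if $\|w\|_\rho\le|\delta|$. We write $w_k$ for its component in $\cH_k$, and we use $w_{<k}$, $\cH_{<k}$ and similar symbols for sums over blocks.

For $V=\mu+f'(v)$, Lemma \ref{green} gives $\|G\cF(v)\|_\rho=o(1)$. The map $u\mapsto f(u)$ is $C^6$ on $H^\rho$. By the contraction principle, for admissible $w$ there is a unique $u=u(w)$ near $v$ with
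\[
P_Zu=w,\qquad P_R\cF(u)=0 .
\]
It is $C^6$ in $w$, and $\|u-v\|_\rho=o(1)$. From now on $V=\mu+f'(u(w))$, $G$ is the corresponding inverse, and
\begin{gather*}
\cS(w)=\tfrac12\av{(D+\mu)u,u}+\tfrac1{p+1}\av{|u|^{p+1}},\qquad M(w)=\av V,\\
\kappa(w)=\av{f'''(u)}-\av{f''(u),Gf''(u)}=\kappa_0+o(1).
\end{gather*}
Since $\cS'(w)y=\av{\cF(u),y}$, we must find a critical point of $\cS$.

Put $Ey=u'(w)y=y-GVy$ and $Y_i=Ey_i$. Then $u''(w)[y_1,y_2]=-G(f''Y_1Y_2)$, where derivatives of $f$ are evaluated at $u$. Therefore
\begin{equation}\label{deriv}
\begin{gathered}
\cS''=\av{(D+V)Y_1,Y_2},\qquad \cS'''=\av{f''Y_1Y_2Y_3},\\
\cS^{(4)}=\av{f'''Y_1Y_2Y_3Y_4}-\sum_{\text{three pairings}}\av{f''Y_1Y_2,Gf''Y_3Y_4},\\
M'=\av{f''Y_1},\qquad M''=\av{(f'''-f''Gf'')Y_1Y_2}.
\end{gathered}
\end{equation}

On $\cH_k$ we use the norm $|y|=\|y\|_\infty+\sup_w\|E(w)y\|_\infty$, the supremum being over admissible $w$. Then $\|y\|\le|y|\lesssim N_k^2\|y\|$. On vectors with $|y_i|\le1$, the forms $\cS'''$, $\cS^{(4)}$, $M'$, $M''$ are $O(1)$. Estimating in the algebra $H^2$, we see that $\cS^{(5)}$, $M'''$, $\kappa'$ are $O(N_k^{C_0})$, where $k$ is the highest block among their arguments.

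The next lemma is the only place where we use that $p$ is not an odd integer. It is proved in Appendix \ref{appB}.

\begin{lemma}\label{force}
Let $w\in\cH_{<k}$ be admissible, and fix $c>0$.

(i) For $L\ge cN_k$ and $i=1,2,3$,
\[
\|P_{>L}u\|=o(L^{-p-5/2}),\qquad\|P_{>L}f^{(i)}(u)\|\lesssim L^{-p+i-1/2}.
\]

(ii) For $y\in\cH_k$ we have $\cS'(w)y=\av{\chi,Ey}+o(r_k^3)|y|$. Here $\chi\in\cH$ has its spectrum within $N_k/20$ of $Z_k$, and its coefficients there are $(K_0+O(1/N_k))(nj)^{-p-1}$, with $|K_0|\asymp1$.
\end{lemma}

Lemmas \ref{green}(ii) and \ref{force}(i) give two localization rules.
\begin{itemize}
\item[(L1)] For admissible $w$ and $L\ge|\delta|^{-1/2}$, the operator $G$ and multiplication by $f^{(i)}(u)$, $1\le i\le3$, move frequencies by at most $L$, up to an error $O(L^{-\rho+C_0})$.
\item[(L2)] If $w\in\cH_{<k}$ and $L\ge cN_k$, the error is $O(L^{-p+C_0})$.
\end{itemize}
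The errors are in $L^2$. Summing over dyadic $L$ gives the same bounds for $\tail_L$, with a larger $C_0$.

\subsection{Small eigenvalues of a block}

For $w\in\cH_{<k}$, let $T_k(w)$ be the symmetric operator on $\cH_k$ defined by $\cS''(w)$.

\begin{lemma}\label{eigen}
$T_k(w)$ has at most one eigenvalue in $[-N_k^{-5},N_k^{-5}]$, counted with multiplicity. If there is one, its eigenfunction $\psi$, with $\|\psi\|=1$, satisfies
\[
|\psi|\lesssim1,\qquad|\cS'(w)\psi|\asymp r_k^3,\qquad\cS^{(4)}(w)[\psi,\psi,\psi,\psi]=3\kappa_0-\tfrac34\gamma+o(1).
\]
\end{lemma}

\begin{proof}
We drop the index $k$ from $N,q,q',e$ and put $\epsilon=1/t_k$. Let $\psi$ be any unit vector in the spectral subspace of this interval. Write
\[
\psi=\sum_t2\psi_t\sin(tq\tau)\sin(tq'x)=\re A(\xi_-)-\re A(\xi_+),
\]
where $A(\xi)=\sum\psi_te^{it\xi}$ and $\xi_\pm=q\tau\pm q'x$.

\emph{Localization.} The function $(D+V)E\psi$ vanishes on $R$ and equals $T_k\psi$ on $Z_k$. On the other blocks it is $O(N^{-5})$, by (L1). Let $Z^c,G^c$ correspond to the threshold $M_0/100$, and let $\psi^c=P_{Z^c}\psi$. Then
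\[
E\psi=\psi^c-G^cV\psi^c+O(N^{-5}).
\]
By Lemma \ref{green}(ii), $\psi$ is supported in $0.98\le\epsilon t\le1.02$ up to $O(N^{-5})$.

Now let $\tilde w$ be any admissible point, with potential $\tilde V$. Up to $O(N^{-5})$, the spectrum of $E(\tilde w)\psi-\psi$ consists of sites of $R$ within $N/100$ of these central sites. In the positive quadrant, no such site is parallel to $e$. The coefficients there are those of $-D^{-1}\tilde VE(\tilde w)\psi$. Each value of $\det(\nu,e)$ is taken by $O(t_k)$ of these sites. Lemma \ref{arith}(iii) and the Cauchy--Schwarz inequality give
\begin{equation}\label{dress}
\|E(\tilde w)\psi-\psi\|=o(\epsilon),\qquad\|E(\tilde w)\psi-\psi\|_\cA=o(1).
\end{equation}

\emph{The modulus of $A$.} Let $W(\xi)=M_0^{-1}\sum_s\hat V(se)e^{is\xi}$. It is real, and equals $1+o(1)$ in $C^1$. Take the coefficients of $(D+V)E\psi$ at the sites $te$ of the block. By \eqref{dress},
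\[
\epsilon^2A''+WA=o(\epsilon)\quad\text{in }L^2 .
\]
Here the other three quadrants, and the frequencies of $WA$ outside the block, contribute $O(N^{-5})$.

It follows that $|\epsilon A'|^2+W|A|^2$ and $\epsilon\operatorname{Im}(\bar AA')$ have total variation $o(1)$. So $A$ is bounded, and $|\epsilon A'-iA|^2$ has oscillation $o(1)$. The mean of the latter is $\sum(\epsilon t-1)^2\psi_t^2\le\|\epsilon^2A''+A\|^2=o(1)$. Hence
\begin{equation}\label{wkb}
\epsilon A'-iA=o(1),\qquad|A|=1+o(1)\qquad\text{uniformly.}
\end{equation}
The real linear form $\psi\mapsto A(0)$ thus vanishes on no unit vector, so the subspace has dimension at most one. By \eqref{dress}, $|\psi|\lesssim1$.

\emph{The force.} By Lemma \ref{force}(ii) and \eqref{dress},
\[
\cS'(w)\psi=K_0r_k^3\Big(\sum_t(\epsilon t)^{-2p-2}\psi_t+o(1)\Big).
\]
On the block, $(\epsilon t)^{-2p-2}=1+(\epsilon t-1)\phi(\epsilon t)$ for a fixed $\phi\in C_c^\infty$. The multiplier $\phi(\epsilon t)$ is bounded on $L^\infty$, uniformly in $\epsilon$. By \eqref{wkb}, the sum is $A(0)+o(1)=\pm1+o(1)$.

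\emph{The quartic term.} By \eqref{dress} we may replace $E\psi$ by $\psi$ in \eqref{deriv}. The pair $(\xi_+,\xi_-)$ is uniformly distributed on the torus, so
\[
\av{\psi^4}=\tfrac34\av{|A|^4}+\tfrac32=\tfrac94+o(1).
\]
The spectrum of $\psi^4$ lies in $q\mathbb Z\times q'\mathbb Z$. Hence $\av{f'''\psi^4}=\frac94\gamma+o(1)$.

Up to $o(1)$, the function $\psi^2-1$ is a combination of $\re A(\xi_\pm)^2$ and $\re A(\xi_+)\re A(\xi_-)$. Multiply these by $P_{\le q/10}f''(u)$, which has no constant term. The products live where $|D|\gtrsim1/|\delta|$. For the first two this is Lemma \ref{arith}(iii). For the last, one coordinate exceeds $1.5N$ and the other is below $N/2$. So $G(f''\psi^2)=Gf''+o(1)$, and $\cS^{(4)}=\frac94\gamma-3(\gamma-\kappa_0)+o(1)$.
\end{proof}

\subsection{Structure of the reduced Hessian}

We now show that, to leading order, different blocks interact only through $M$. Put $\theta=|\delta|^{1/30}$. In this subsection each of $y,y',z,z'$ lies in a single block and has $|\cdot|\le1$.

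\begin{lemma}\label{multi}
Let $w\in\cH_{<l}$ with $\|w\|_\rho\le|\delta|/2$. Let $y,y'\in\cH_l$, $z\in\cH_i$ and $z'\in\cH_j$, where $i\le j<l$. Then, at $w$:
\begin{itemize}
\item[(i)] $M'y$, $M''[y,z]$, $\cS'''[y,z,z']$ and the restriction of $\cS'''$ to $\cH_l$ are $O(N_l^{-p+C_0})$;
\item[(ii)] $\cS''[y,z]=O(N_l^{-1.4p+C_0})$;
\item[(iii)] $M''[y,y']=\kappa(w)\av{y,y'}+O(\theta^l)$;
\item[(iv)] $\cS'''[z,y,y']=(M'z)\av{y,y'}+O\big(\theta^{l-i}(r_i+\sum_{s\ge i}|w_s|)\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply (L2) to each factor in \eqref{deriv}. Up to the stated error, the integrands have no frequency below $N_l/2$.

(ii) For $|s|\le N_l^{-0.6p}$ the point $w+sz$ is admissible. The function $s\mapsto\cS'(w+sz)y$ is $O(N_l^{-2p+C_0})$ by Lemma \ref{force}. Its second derivative is $O(N_l^{-p+C_0})$ by (i). Taylor's formula gives the bound on its first derivative.

(iii) Let $h$ be bounded, with the symmetries of $V$, and let $s\le l$. Split $h$ into its mean, its other frequencies up to $q_s/10$, and the rest. Since $Gy=0$, Lemma \ref{arith}(ii),(iv) gives
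\begin{equation}\label{pair}
\|G(hy)\|\lesssim(C|\delta|)^{l-s+1}\|h\|_\infty+\tail_{q_s/10}(h).
\end{equation}
Taking $h=V$ and $s=\lceil l/2\rceil$, we get $\|Ey-y\|\lesssim\theta^{10l}$. The spectrum of $yy'$ lies in $q_l\mathbb Z\times q_l'\mathbb Z$. So for any $h$,
\begin{equation}\label{mean}
|\av{h\,Ey\,Ey'}-\av h\av{y,y'}|\lesssim\theta^{10l}\|h\|+\tail_{q_l/2}(h).
\end{equation}
Now take $h=f'''-f''Gf''$.

(iv) Let $h=f''Ez$ and $\Xi(w)=\av{h\,Ey\,Ey'}-\av h\av{y,y'}$. By (L1), $\tail_L(h)\lesssim1/L$ for $L\ge10N_i$. Thus \eqref{mean} gives $\Xi=O(\theta^{10l})$.

At the point $w_{<i}$ there is a second bound. By (L2), up to $O(N_i^{-p+C_0})$, the spectrum of $h$ lies in $N_i/2\le|\nu|\le2N_i$, and that of $Ey\,Ey'$ lies within $N_i/5$ of $q_l\mathbb Z\times q'_l\mathbb Z$. These sets are disjoint, so $\Xi(w_{<i})=O(N_i^{-p+C_0})$. The two bounds together give
\[
|\Xi(w_{<i})|\lesssim\theta^lN_i^{-0.9p+C_0}\le\theta^lr_i .
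\]

It remains to show that $\Xi'z'=O(\theta^{l-i})$ on the segment from $w_{<i}$ to $w$. Put $h_1=f''Ez'$ and $h_2=f'''Ez\,Ez'-f''G(f''Ez\,Ez')$. By \eqref{deriv},
\[
\Xi'z'=\av{h_2Ey\,Ey'}-\av{h_2}\av{y,y'}-\av{G(hEy),h_1Ey'}-\av{G(hEy'),h_1Ey}.
\]
The first two terms together are $O(\theta^l)$, by \eqref{mean} and (L1). In the last two, replace $Ey$ and $Ey'$ inside $G$ by $y$ and $y'$, and use \eqref{pair} with $s=\lceil(i+l)/2\rceil>i$.
\end{proof}

Put $\vartheta=|\delta|^{-1/2}$. The size of block $i$ will be measured by
\begin{equation}\label{scales}
b_i=X_ir_i,\qquad X_0=1,\qquad1\le X_i\le2\vartheta X_{i-1}.
\end{equation}
By Lemma \ref{arith}(ii), any such sequence has $X_i\le N_i$ and $b_{i+1}\le|\delta|b_i$.

\begin{lemma}\label{structure}
Let $w$ lie in finitely many blocks, with $|w_i|\lesssim b_i$. Then $\|w\|_\rho\le|\delta|/2$. For $y,y'\in\cH_l$ and $z\in\cH_i$ with $i<l$,
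\begin{align}
M(w)&=M(w_{<l})+\tfrac12\kappa_0\|w_l\|^2+o(b_l^2),\label{s0}\\
M'(w)y&=\kappa(w)\av{w_l,y}+O(\theta^lb_l),\label{s1}\\
\cS''(w)[z,y]&=\kappa(w)^{-1}(M'(w)z)(M'(w)y)+O(\theta^{l-i}b_ib_l),\label{s2}\\
\cS''(w)[y,y']&=\av{T_l(w_{<l})y,y'}+\tfrac12\cS^{(4)}(w_{<l})[w_l,w_l,y,y']+o(b_l^2).\label{s3}
\end{align}
If $w,\tilde w\in\cH_{<l}$ both obey these bounds, then
\begin{equation}\label{s4}
\av{(T_l(\tilde w)-T_l(w))y,y'}=(M(\tilde w)-M(w))\av{y,y'}+o(1)\max_ib_i|\tilde w_i-w_i| .
\end{equation}
\end{lemma}

\begin{proof}
We have $\|w\|_\rho\lesssim\sum N_i^{\rho+1}r_i=o(|\delta|)$. Add the blocks $j>l$ one at a time. By Lemma \ref{multi}(i), the term linear in $w_j$ is negligible each time. So block $j$ changes $M$ and the entries of $\cS''$ above by $O(b_j^2)$, and changes $M'y$ by $O(N_j^{C_0}b_j^2)$.

Then expand in $w_l$ at $w_{<l}$, and use Lemma \ref{multi}. This gives \eqref{s0} and \eqref{s3}. It gives \eqref{s1} because $\kappa(w)-\kappa(w_{<l})=O(N_l^{C_0}b_l)$. Since $N_l^{-1.4p+C_0}\le b_l^2\le\theta^{l-i}b_ib_l$, it also gives
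\[
\cS''(w)[z,y]=(M'(w_{<l})z)\av{w_l,y}+O(\theta^{l-i}b_ib_l).
\]
Here $M'(w_{<l})z=M'(w)z+O(b_l)=O(b_i)$, so \eqref{s2} follows from \eqref{s1}. Finally, \eqref{s4} is the integral of Lemma \ref{multi}(iv) along a segment.
\end{proof}

\section{Existence of the solution}

\subsection{The induction}

Starting from $w^0=0$, we construct critical points $w^i$ of the restriction of $\cS$ to $\cH_{\le i}$. With $w^i$ come a number $X_i$ as in \eqref{scales}, an amplitude $a_i>0$, and a Hilbert norm $\|\cdot\|_{(i)}$ on $\cH_i$. Let $\Delta_i$ be the form $\cS''(w^i)-\kappa_0\,w^i_i\otimes w^i_i$ on $\cH_i$, and put $\alpha_i=a_i/b_i$. We require the following.
\begin{itemize}
\item[(a)] $\alpha_i\le K$ and $|w^i_i|\le Ka_i$.
\item[(b)] $b_j|w_j^i-w_j^{i-1}|\le K'a_i^2$ for $j<i$, and $|M(w^i)-M(w^{i-1})|\le K'b_i^2$.
\item[(c)] $b_i|y|\le K\|y\|_{(i)}$. As a map from $(\cH_i,\|\cdot\|_{(i)})$ to its dual, $\Delta_i$ has an inverse of norm at most $2$.
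\item[(d)] Either $i$ is \emph{nonresonant}, and then $X_i=\vartheta X_{i-1}$ and $\alpha_i=X_i^{-3}$; or $i$ is \emph{resonant}, and then $\alpha_i\ge X_i^{-3}/K$ and $\av{w^i_i,\Delta_i^{-1}w_i^i}\le-\alpha_i^2/K$.
\end{itemize}
The constant $K$ depends only on $p$. We then choose $K'$, and finally $\delta_0$.

Assume (a)--(d) for $i<k$, and put $w'=w^{k-1}$. Let $g$ and $H$ be the restrictions of $M'(w')$ and $\cS''(w')$ to $\cH_{<k}$. On this space define
\[
\|\eta\|_+^2=\sum_{i<k}\|\eta_i\|_{(i)}^2,\qquad\|\eta\|_g=\|\eta\|_++|\av{g,\eta}| ,
\]
and let $\|\cdot\|_-$ be dual to $\|\cdot\|_+$.

\subsection{Inverse of the Hessian}

\begin{lemma}\label{inverse}
(i) As a map from $(\cH_{<k},\|\cdot\|_g)$ to its dual, $H$ has an inverse bounded in terms of $p$ and $K$. Moreover
\[
c_*:=\tfrac12\kappa_0-\tfrac18\gamma-\tfrac12\av{g,H^{-1}g}\in[\kappa_0-\gamma/4,\,-\gamma/16].
\]

(ii) Let $b_k$ be as in \eqref{scales}. Let $w=w'+\eta+y$, where $\eta\in\cH_{<k}$, $y\in\cH_k$, $\|\eta\|_g\lesssim b_k^2$ and $|y|\lesssim b_k$. Then $M(w)-M(w')=O(b_k^2)$. On $\cH_{<k}$ we have $\|M'(w)-g\|_-=o(1)$, and the form $\cS''(w)-H$ is $o(1)$ for the norm $\|\cdot\|_g$.
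\end{lemma}

\begin{proof}
(ii) We have $\sum|\eta_j|+|y|\lesssim b_k$ and $M''=O(1)$. Hence $\|M'(w)-g\|_-\lesssim b_k/b_{k-1}=o(1)$. With \eqref{s0}, this gives $M(w)-M(w')=O(b_k^2)$.

Let $j\le i<k$. By (b), both $b_j|w_j-w_j^i|$ and $M(w)-M(w^i)$ are $O(b_{i+1}^2)=o(b_i^2)$. By \eqref{s0}, $M(w_{<i})-M(w^i_{<i})$ is $o(b_i^2)$ as well. Then \eqref{s3} and \eqref{s4} show that $\cS''(w)-\cS''(w^i)=o(b_i^2)$ on $\cH_i$. Use \eqref{s1} on the diagonal blocks, and \eqref{s2} with Schur's test on the others. With $\Delta=\bigoplus\Delta_i$ we obtain, for the norm $\|\cdot\|_+$,
\[
\cS''(w)=\Delta+\kappa(w)^{-1}M'(w)\otimes M'(w)+o(1).
\]
For the norm $\|\cdot\|_g$, both $\cS''(w)$ and $H$ therefore equal $H^0+o(1)$, where $H^0=\Delta+\kappa_0^{-1}g\otimes g$.

(i) By \eqref{s1} and (b), $g_i=\kappa(w')w_i^i+d_i$, where
\[
\|d_i\|_-\lesssim\theta^i+\sum_{j>i}|\delta|^{j-i}\alpha_j .
\]
With $\Sigma=\sum_{i<k}\alpha_i^2$, it follows that $\|d\|_-^2=o(1+\Sigma)$ and $\|g\|_-^2\lesssim\Sigma+o(1)$.

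Along a run of nonresonant indices, $X_i$ is multiplied by $\vartheta$ at each step. By (d), the run contributes $O(\vartheta^{-6}\alpha_j^2)$ to $\Sigma$, where $j$ is the resonant index preceding it. An initial run contributes $O(\vartheta^{-6})$. So the nonresonant indices contribute $o(1+\Sigma)$ in all, and (d) gives
\[
Q:=\av{g,\Delta^{-1}g}\le-c\Sigma+o(1).
\]
Since $\kappa_0<0$, the number $\Lambda=1+Q/\kappa_0$ satisfies $\Lambda\ge1-o(1)$ and $\Lambda\gtrsim1+\|g\|_-^2$.

The solution of $H^0\eta=h+sg$ is
\[
\eta=\Delta^{-1}h+\frac{s-\av{g,\Delta^{-1}h}/\kappa_0}{\Lambda}\,\Delta^{-1}g,\qquad\av{g,\eta}=\frac{\av{g,\Delta^{-1}h}+sQ}{\Lambda}.
\]
Hence $\|\eta\|_g\lesssim\|h\|_-+|s|$. This bounds the inverse of $H^0$, and so that of $H$. It also gives
\[
c_*=\frac{\kappa_0}{2\Lambda}-\frac\gamma8+o(1).\qedhere
\]
\end{proof}

\subsection{Adding a block}

Write $N=N_k$, $r=r_k$, $T=T_k(w')$, and let $\Phi$ be the restriction of $\cS'(w')$ to $\cH_k$. By Lemma \ref{force}, $\|\Phi\|\lesssim N^{C_0}r^3$. Let $\lambda,\psi$ be the eigenpair of Lemma \ref{eigen}, if it exists, and put $\varphi=\av{\Phi,\psi}$. We choose the sign of $\psi$ so that $\varphi>0$. On the orthogonal complement of $\psi$ (on all of $\cH_k$ if there is no $\psi$) we have $\|T^{-1}\|\le N^5$.

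\medskip\noindent\emph{Choice of $b=b_k$ and $a=a_k$.} We call $k$ resonant if $\lambda$ exists and $|\lambda|<(\vartheta X_{k-1}r)^2$. In that case put $b^2=|\lambda|+r^2$, and let $a$ be the unique positive root of
\[
\varphi+\lambda a+c_*a^3=0 .
\]
Since $\varphi\asymp r^3$ and $-c_*\asymp1$, we have
\begin{equation}\label{root}
r^3/b^2\lesssim a\lesssim b,\qquad\lambda^*:=\lambda+(c_*-\tfrac\gamma4)a^2=-\frac\varphi a-\frac\gamma4a^2\asymp-b^2 .
\end{equation}
Let $T^*$ be $T$ with the eigenvalue $\lambda$ replaced by $\lambda^*$. If $k$ is nonresonant, put $b=\vartheta X_{k-1}r$, $a=r^3/b^2$ and $T^*=T$.

In both cases \eqref{scales} holds, and $rN^{-2}\lesssim a\lesssim rN$. Define $\|y\|_{(k)}^2=\av{|T^*|y,y}$. Then
\begin{equation}\label{norms}
b|y|\lesssim\|y\|_{(k)},\qquad\text{and}\qquad b|y|=o(1)\|y\|_{(k)}\ \text{ if }y\perp\psi .
\end{equation}
The constants in \eqref{root} and \eqref{norms} depend only on $p$, because the interval containing $c_*$ does.

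\medskip\noindent\emph{The lower blocks.} Let $y\in\cH_k$ with $|y|\le Ka$. For $z\in\cH_i$ with $i<k$ and $|z|\le1$, Lemma \ref{multi}(ii),(iv) gives
\[
\cS'(w'+y)z=\tfrac12\|y\|^2\av{g,z}+O(\theta^{k-i}b_ia^2).
\]
The error is $o(a^2)$ in $\|\cdot\|_-$. By Lemma \ref{inverse} and the contraction principle, there is $\eta=\eta(y)$, continuous in $y$, for which $\cS'(w'+\eta+y)$ vanishes on $\cH_{<k}$. It satisfies
\begin{equation}\label{eta}
\big\|\eta+\tfrac12\|y\|^2H^{-1}g\big\|_g=o(a^2).
\end{equation}
This gives (b), with $K'$ depending only on $p$ and $K$.

\medskip\noindent\emph{The new block.} Expand $\cS'(w'+\eta+y)$ on $\cH_k$ in powers of $y$. By Lemma \ref{multi}(ii), the constant term is $\Phi+o(a^3)$. By Lemma \ref{multi}(i), the quadratic term is $o(a^3)$. The linear term is given by \eqref{s4} and \eqref{eta}. The remaining equation is therefore
\begin{equation}\label{block}
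\Phi+Ty-\tfrac12\av{g,H^{-1}g}\|y\|^2y+\tfrac16\cS^{(4)}(w')[y,y,y,\cdot]=o(a^3).
\end{equation}
The error is continuous in $y$, and is measured in the norm dual to $|\cdot|$.

Suppose $k$ is nonresonant. Then $|T^{-1}\Phi|\lesssim r^3/b^2=a$, with a constant depending only on $p$. The operator $T^{-1}$ maps the cubic terms and the error to $O(a^3/b^2)=o(a)$. Brouwer's theorem gives a solution with $|y|\le Ka$.

Suppose $k$ is resonant. Write $y=s\psi+y^\perp$, with $|s-a|\le\varepsilon a$ and $|y^\perp|\le a^2$. The part of \eqref{block} orthogonal to $\psi$ is a fixed point equation $y^\perp=O(N^{C_0}r^3)$, which preserves this ball. By Lemma \ref{eigen}, the part along $\psi$ is
\[
\varphi+\lambda s+c_*s^3=o(a^3).
\]
For $\varepsilon\le1/10$ the derivative of the left side is $-\varphi/a+c_*(3s^2-a^2)\le c_*a^2$. So the difference of the two sides has opposite signs at $s=(1\pm\varepsilon)a$, for some $\varepsilon=o(1)$. Brouwer's theorem again gives a solution.

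\medskip\noindent\emph{The inductive conditions.} Put $w^k=w'+\eta+y$, so that (a) holds. By \eqref{s3}, \eqref{s4} and \eqref{eta},
\[
\Delta_k=T-\tfrac12\av{g,H^{-1}g}\|y\|^2+\tfrac12\cS^{(4)}(w')[y,y,\cdot,\cdot]-\kappa_0\,y\otimes y+o(b^2).
\]
In the nonresonant case this is $T+o(b^2)$. In the resonant case it is $T+O(b^2)$, and its $(\psi,\psi)$ entry is
\[
\lambda+\big(c_*-\tfrac12\kappa_0+\tfrac18\gamma\big)a^2+\big(\tfrac32\kappa_0-\tfrac38\gamma\big)a^2-\kappa_0a^2+o(b^2)=\lambda^*+o(b^2).
\]
By \eqref{norms}, in both cases $\Delta_k=T^*+o(1)$ for the norm $\|\cdot\|_{(k)}$. This proves (c). In the resonant case $\av{y,\Delta_k^{-1}y}=(1+o(1))a^2/\lambda^*$, and (d) follows from \eqref{root}. The induction is complete.

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{local}]
By (a) and (b), $\|w^k-w^{k-1}\|_\rho\lesssim N_k^{\rho+1}r_k$, which is summable. So $w^k$ converges in $H^\rho$ to an admissible $w$; if there are finitely many blocks, we take the last $w^k$. By continuity $\cS'(w)$ vanishes on every block. Hence $\cF(u(w))=0$.
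\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Decrease $\delta_0$ so that all solutions in Theorem \ref{local} satisfy $\av{u,\sin\tau\sin x}\ge c>0$. This is possible by Lemma \ref{profile}(i), and it makes $2\pi$ their minimal period in $\tau$.

Let $\Omega=2\pi/T$. For every large integer $l$ there is an integer $k\ge1$ such that $\delta=(k\Omega/l)^2-1$ has the sign chosen in \eqref{string} and $\delta_0/2\le|\delta|\le\delta_0$. Put $\mu=m/(l^2\delta)$, so that $|\mu|\le|\delta|$ for large $l$. If $u$ solves \eqref{scaled}, then
\[
(l^2|\delta|)^{1/(p-1)}\,u(k\Omega t,lx)
\]
solves \eqref{string} and has minimal period $T/k$. It is of class $C^{\rho-2}$, and $\rho-2\ge p/2$. Its supremum tends to infinity with $l$. When $T$ is small, a suitable large $l$ exists with $k=1$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{profile}}\label{appA}

In this appendix constants are absolute and limits refer to $p\to\infty$.

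\medskip\noindent\emph{Existence and (i).} The elements of $P_d\cH$ are the functions $v=P(\tau-x)-P(\tau+x)$, where $P$ is even and $P(\xi+\pi)=-P(\xi)$. For them $\av{-Dv,v}=2\av{P'^2}$. By compactness, $\av{|v|^{p+1}}$ has a maximum on $\av{P'^2}=1$. A multiple of a maximizer solves $Dv+P_df(v)=0$, that is,
\[
P''+\Gamma'(P)=0,\qquad\Gamma(y)=\tfrac1{p+1}\,\mathbb E|y+Y|^{p+1}.
\]
Here $Y$ is the value of $P$ at a uniformly random point. This equation gives the stated regularity.

The function $\Gamma$ is even and $\Gamma''>0$. So $P$ oscillates monotonically between $h=P(0)$ and $-h$, and we may take $h>0$. If its minimal period were $2\pi/l$ with $l>1$, then $P(\cdot/l)$ would have the same distribution and smaller $\av{P'^2}$. Hence $P'<0$ on $(0,\pi)$ and $P''(0)<0$. Thus $P(\xi)=Q(\cos\xi)$ with $\min Q'>0$, and the mean value theorem gives (i).

Since $P$ is concave on $[-\pi/2,\pi/2]$, we also have
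\begin{equation}\label{mass}
\operatorname{Prob}(Y\ge h(1-1/p))\ge1/(2p).
\end{equation}

\noindent\emph{(ii).} Write $y=h(1-2z/p)$ with $0\le z\le p/2$. For $i=1,2$ we claim that
\[
(2h/p)^i\,\Gamma^{(i)}(y)/\Gamma(h)\to e^{-z}
\]
locally uniformly, and that the left side is at most $Ce^{-z/2}$. The limit holds because, by \eqref{mass}, the values $Y<h(1-p^{-1/2})$ are negligible. For the bound, use $y+Y\le(h+Y)(1-z/p)$ when $Y\ge0$, and the symmetry of $Y$.

Put $P(\xi)=h(1-2z(\ell\xi)/p)$ on $[0,\pi/2]$, where $\ell^2=\frac12(p/2h)^2\Gamma(h)$. The equation for $z$ tends to $z''=2e^{-z}$, so $z(\zeta)\to2\log\cosh\zeta$. By convexity $z\ge\zeta-C$. Hence the weight $\varpi=\Gamma''(P)/\ell^2$, extended by zero to $[0,\infty)$, tends to $2\cosh^{-2}\zeta$ and is at most $Ce^{-\zeta/2}$.

The best constant in
\[
\int\varpi B^2\le C\int B'^2\qquad\Big(\int\varpi B=0\Big)
\]
is the norm of the integral operator with kernel $\int_0^{\min(\zeta,\zeta')}\varpi\int_{\max(\zeta,\zeta')}^\infty\varpi\big/\int\varpi$. These kernels converge in $L^2$. For the limiting weight, the substitution $s=\tanh\zeta$ turns the two integrals into $2\int_0^1B^2ds$ and $\int_0^1(1-s^2)B_s^2ds$. The first positive eigenvalue of the Legendre operator on even functions is $6$, so the limiting constant is $1/3$. For large $p$ it is at most $3/8$.

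Thus, for $\phi=B(\tau-x)-B(\tau+x)$ in a subspace of codimension one,
\begin{equation}\label{second}
\av{f'(v)\phi^2}\le4\av{\Gamma''(P)B^2}\le\tfrac34\av{-D\phi,\phi}.
\end{equation}
The compact operator $(-D)^{-1}P_df'(v)$ has the eigenvector $v$, with eigenvalue $p$. By the min--max principle all its other eigenvalues are at most $3/4$. This proves (ii). It also shows that the outer inequality in \eqref{second} holds whenever $\av{f(v),\phi}=0$.

\medskip\noindent\emph{(iii).} Let $m_s=\av{|v|^s}$, so that $\gamma=p(p-1)(p-2)m_{p-3}>0$. Put
\[
d=1-\frac{m_{p-1}^2}{m_{p+1}m_{p-3}}=\min_s\frac{\av{|v|^{p-3}(1-sv^2)^2}}{m_{p-3}} .
\]
By \eqref{mass}, $m_{p-3}\ge c(2h)^{p-3}p^{-2}$. Take $s=(2h)^{-2}$ and split the integral at $|v|=2h(1-10\log p/p)$. This gives $d=O(p^{-2}\log^2p)$.

The line $\mathbb Rv$ and the hyperplane $\av{f(v),\phi}=0$ are orthogonal for $L_0$. The line contributes
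\[
\frac{\av{f''(v),v}^2}{\av{L_0v,v}}=p^2(p-1)m_{p-3}(1-d)
\]
to $\gamma-\kappa_0$. On the hyperplane $-\av{L_0\phi,\phi}\ge\frac13\av{f'(v)\phi^2}$, so its contribution is at least
\[
-3\min_s\av{(f''(v)-sf(v))^2/f'(v)}=-3p(p-1)^2m_{p-3}\,d .
\]
Therefore $-\kappa_0\ge p(p-1)m_{p-3}\,(2-(4p-3)d)$, which is positive for large $p$.\qed

\section{Proof of Lemma \ref{force}}\label{appB}

Let $L\ge cN_k$, and let $L'$ be a sufficiently small fixed multiple of $L$. Put $u_\flat=P_{\le L'}u$ and $u_\sharp=u-u_\flat$. By Lemma \ref{arith}(ii), $u_\sharp$ is supported in $R$.

\medskip\noindent\emph{The singularities of $f(u_\flat)$.} Write $u_\flat=U\sin\tau\sin x$. The quotient $\sin n\tau/\sin\tau$ is a sum of $n$ exponentials of frequency less than $n$. So $U$ is a trigonometric polynomial of degree at most $L'$, with $\sum|\nu||\hat U(\nu)|\lesssim1$ and $U=U_0+o(1)\ge c$. It is also bounded in $H^4$.

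In a complex strip of width $\log L'/(4L')$, $U$ stays within $o(1)$ of its values on the real torus. Hence the Fourier coefficients of $U^{p-i}$ are $O(L'^{-|\nu|/4L'})$. By the choice of $L'$, those with $|\nu|\ge L/100$ have sum $O(L^{-10p})$.

For $0\le i\le3$, the function $f^{(i)}(u_\flat)$ is a constant times $f^{(i)}(\sin\tau)f^{(i)}(\sin x)U^{p-i}$. The coefficients of $f^{(i)}(\sin\tau)$ are $O(|n|^{-p+i-1})$. For odd $n\to\infty$, the two endpoints give
\[
\int_0^\pi\sin^p\tau\,\sin n\tau\,d\tau=2\Gamma(p+1)\cos(\pi p/2)\,n^{-p-1}(1+O(1/n)),
\]
where $\Gamma$ is now Euler's function. The factor $\cos(\pi p/2)$ is not zero. Convolution with the coefficients of $U^{p-i}$ gives
\begin{equation}\label{flat1}
\|P_{>L/2}f^{(i)}(u_\flat)\|\lesssim L^{-p+i-1/2}.
\end{equation}
For $n,j\ge L/5$ it shows that the coefficient of $f(u_\flat)$ is
\begin{equation}\label{flat2}
(K_0+O(1/L))(nj)^{-p-1},
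\end{equation}
where $K_0$ is a fixed nonzero multiple of $U(0,0)^p$.

\medskip\noindent\emph{(i).} We have, pointwise,
\begin{equation}\label{taylor}
\cF(u)=\cF(u_\flat)+(D+V)u_\sharp+O(u_\sharp^2).
\end{equation}
Since $\|u_\sharp\|\lesssim L^{-\rho}$ and $\|u_\sharp\|_\infty\lesssim L^{2-\rho}$, it follows that
\[
u_\sharp=-G\cF(u_\flat)+O(L^{-2\rho+2}),\qquad\|JP_R\cF(u_\flat)\|\lesssim L^{-\rho}.
\]

The part of $P_R\cF(u_\flat)$ with frequencies up to $L/2$ is therefore $O(L^{3-\rho})$. By Lemma \ref{green}(ii), it contributes $O(L^{-2\rho+C_0})$ to $P_{>L}u$. The other part is $P_RP_{>L/2}f(u_\flat)$. Where $\min(|n|,|j|)<L/5$ we use $|D|\gtrsim L^2/|\delta|$ and \eqref{flat1}. Elsewhere we use \eqref{flat2}. By Lemma \ref{green}(i),
\[
\|P_{>L}u\|\lesssim|\delta|L^{-p-5/2}+L^{-2p-1}+L^{-2\rho+C_0}=o(L^{-p-5/2}).
\]
As $c$ is arbitrary, this bound holds for $\|u_\sharp\|$ too. With \eqref{flat1} it gives the bound for $f^{(i)}(u)$.

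\medskip\noindent\emph{(ii).} Take $L=N=N_k$. Let $V_\flat=P_{\le L'}V$, let $G_\flat$ be the corresponding inverse, and put $\Psi=y-G_\flat V_\flat y$. By (i), $\|\Psi-Ey\|_\cA\lesssim N^{-p+C_0}\|y\|$. In particular $\|\Psi\|_\infty\lesssim|y|$.

The function $\cF(u)$ is supported in $Z$, and $P_R(D+V_\flat)\Psi=0$. So \eqref{taylor} gives
\[
\cS'(w)y=\av{\cF(u),\Psi}=\av{\cF(u_\flat),\Psi}+\av{u_\sharp,(V-V_\flat)\Psi}+O(\|u_\sharp\|^2|y|).
\]
By (i), the last two terms are $o(N^{-p-5/2})N^{-p+1/2}|y|=o(r_k^3)|y|$. By Lemma \ref{green}(ii), the spectrum of $\Psi$ lies within $N/20$ of $Z_k$, up to $O(N^{-10p})\|y\|$. On those sites $\cF(u_\flat)$ agrees with $f(u_\flat)$. Let $\chi$ be this part of $f(u_\flat)$, and apply \eqref{flat2}.\qed

\end{document}
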